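\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hff}{\mathcal H}
\newcommand{\MF}{\mathscr F}
\newcommand{\SQ}{\mathscr Q}
\newcommand{\bC}{\mathbf C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}

\title[Smooth level sets of nonlinear potentials]{Smooth level sets and optimal curvature estimates for nonlinear potentials with $p$ close to $1$}
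\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Benatti, Pluda and Pozzetta proved that almost every level set of a $p$-capacitary potential is a curvature varifold with square integrable second fundamental form. We improve this regularity for $p$ close to $1$, with a threshold independent of the manifold and of the potential. In dimension $n\le 10$ almost every level set is smooth, and the monotonicity formulas hold classically on an open set of times of full measure. In every dimension the second fundamental form is $q$-integrable in space and time for any prescribed $q<10$. The exponent $10$ is optimal for $n\ge8$. For $n\ge11$ we also bound the dimension of the singular set of almost every level.
\end{abstract}
\maketitle

\noindent\underline{Keywords}: nonlinear potential theory, monotonicity formulas, Sard's theorem, minimizing hypersurfaces.

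\section{Introduction}

The level sets of nonlinear potentials are an elliptic substitute for the inverse mean curvature flow. Let $(M,g)$ be a smooth noncompact Riemannian manifold of dimension $n\ge3$, and let $\Omega\subset M$ be compact with $C^{1,1}$ boundary. For $p\in(1,2]$, let $w_p$ solve
\begin{equation}\label{eq:w}
\Div(|\nabla w_p|^{p-2}\nabla w_p)=|\nabla w_p|^p\quad\text{on }M\smallsetminus\Omega,\qquad w_p=0\quad\text{on }\partial\Omega .
\end{equation}
We set $\Omega_t=\Omega\cup\{w_p\le t\}$ and assume that $\Omega_t\Subset M$ for $t\in[0,\overline T)$. The function $e^{-w_p/(p-1)}$ is $p$-harmonic. Moser \cite{Mos07} discovered that the limit $p\to1^+$ produces the weak flow of Huisken and Ilmanen \cite{HI01}. Accordingly, the potential theoretic proofs of the Minkowski and Penrose inequalities \cite{AFM22,AMMO22} use exponents close to $1$.

Benatti, Pluda and Pozzetta \cite{BPP} placed the monotone quantities behind such proofs in a single family. With $\beta=\frac{\alpha}{n-p}-1$, it reads
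\begin{multline*}
\MF_p(t)=e^{\beta t}\int_{\partial\Omega_t}|\nabla w_p|^{\alpha+p-2}\Big[\Big(\frac{n-1}{n-p}-\frac1\alpha\Big)|\nabla w_p|-H\Big]d\Hff^{n-1}\\
-\int_0^te^{\beta s}\int_{\partial\Omega_s}|\nabla w_p|^{\alpha+p-3}\Ric(\nu,\nu)\,d\Hff^{n-1}ds .
\end{multline*}
By \cite[Theorems 1.1 and 3.1]{BPP}, almost every $\partial\Omega_t$ is a curvature varifold whose second fundamental form $h$ is in $L^2$. Moreover, for $\alpha>\frac{n-p}{n-1}$ one has $\MF_p\in W^{1,1}_{\rm loc}$ and, for almost every $t$,
\begin{gather}
\MF_p'(t)=e^{\beta t}\int_{\partial\Omega_t}|\nabla w_p|^{\alpha+p-3}\SQ_p\,d\Hff^{n-1},\label{eq:mono}\\
\SQ_p=(\alpha+p-2)\frac{|\nabla^\top|\nabla w_p||^2}{|\nabla w_p|^2}+|\mathring h|^2+\frac1{p-1}\Big(\alpha-\frac{n-p}{n-1}\Big)\Big(H-\frac{n-1}{n-p}|\nabla w_p|\Big)^2 .\notag
\end{gather}

Varifolds appear because $w_p$ is not smooth at its critical points when $p\ne2$, so that Sard's theorem does not apply. The introduction of \cite{BPP} points out that even the $C^1$ regularity of the level sets is unknown. The same obstacle is circumvented by regularizing the equation in \cite{AMMO22,XYZ23,MY23}. In the plane, critical points of nonconstant $p$-harmonic functions are isolated \cite{Man88}. For $n\ge3$, \cite{Oh26} records that no general bound on the dimension of the critical set is known, and the weighted Hessian estimates of \cite{DPZZ20,Sar22,Kim26} are quadratic.

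Our main result removes this obstacle in dimension at most $10$, for $p$ close to $1$.

\begin{theorem}[Regularity of the level sets]\label{main}
Let $n\ge3$, $q\in[2,10)$ and $\eta\in(0,1/3)$. There is $p_*=p_*(n,q,\eta)\in(1,2]$ such that the following statements hold for every $p\in(1,p_*)$ and all $M$, $\Omega$, $w_p$, $\overline T$ as above.
\begin{enumerate}
\item If $n\le10$, the set $\mathcal C$ of critical values of $w_p$ is closed in $(0,\overline T)$ and has Hausdorff dimension at most $\eta+\max\{n-8,0\}/3<1$. For every $t\in(0,\overline T)\smallsetminus\mathcal C$, $\partial\Omega_t$ is a smooth closed hypersurface. Near such $t$ the function $\MF_p$ is smooth and \eqref{eq:mono} holds pointwise.
\item If $n\ge11$, almost every $\partial\Omega_t$ is smooth outside a closed set of dimension at most $n-11+\eta$.
\item In every dimension, for $0<t_1<t_2<\overline T$,
\begin{equation}\label{eq:Lq}
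\int_{t_1}^{t_2}\int_{\partial\Omega_t}|h|^q+\frac{|\nabla|\nabla w_p||^q}{|\nabla w_p|^q}\,d\Hff^{n-1}dt<+\infty .
\end{equation}
Consequently, $\MF_p\in W^{1,q/2}_{\rm loc}(0,\overline T)$ for $\alpha\ge2$.
\end{enumerate}
\end{theorem}

This follows from a local statement, where $\Crit(u)=\{\nabla u=0\}$.

\begin{theorem}[Sard-type theorem]\label{local}
Let $n,q,\eta$ be as above. There is $p_*=p_*(n,q,\eta)>1$ such that, for $1<p<p_*$, every $p$-harmonic function $u$ on a smooth Riemannian $n$-manifold has the following properties.
\begin{enumerate}
\item If $n\le10$, then $\Hff^\tau(u(\Crit(u)))=0$ for $\tau=\eta+\max\{n-8,0\}/3$.
\item If $n\ge11$, then $\Hff^{n-11+\eta}(\Crit(u)\cap\{u=t\})=0$ for almost every $t$.
\item The function $|\nabla u|^{1-q}|\nabla^2u|^q$, set to $0$ on $\Crit(u)$, is locally integrable.
\end{enumerate}
\end{theorem}

The range of $q$ cannot be enlarged.

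\begin{theorem}[Optimality]\label{sharp}
For every $n\ge8$ and $p\in(1,2]$ there are $M$, $\Omega$, $w_p$ as above, with $\overline T=+\infty$, and $0<t_1<t_2$ such that $\int_{t_1}^{t_2}\int_{\partial\Omega_t}|h|^{10}\,d\Hff^{n-1}dt=+\infty$.
\end{theorem}

One would like almost every level set to be smooth for all $n$ and all $p\in(1,2)$. We neither prove nor disprove this. The threshold $p_*$ comes from compactness and is not explicit, and $n=11$ is the borderline case of our argument.

The number $10$ comes from minimal hypersurfaces. As $p\to1^+$, the level sets of $p$-harmonic functions approach area-minimizing boundaries, called leaves below, which are calibrated by the limit of the fields $|\nabla u|^{p-2}\nabla u$ (see \cite{Juu05,Bac24}). Leaves are singular in codimension $8$, and near the largest stratum $1/|\nabla u|$ behaves like a positive Jacobi field, blowing up as the inverse square of the distance. The balance between these two numbers is due to Chodosh, Mantoulidis and Schulze \cite{CMS23,CMS24}, who used it for the generic regularity of minimizers up to dimension $10$, building on \cite{HS85,Sim08,Wan24}. Dimension $11$ was reached in \cite{CMSW25}. Our treatment of the singular leaves is modeled on \cite{CMS24}.

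Those results do not transfer directly to a fixed $p>1$, because the equation loses its ellipticity in the limit and the critical set is not stable under weak convergence. We supply two estimates. The first says that critical points stay away from regular points of the leaves. It combines a De Giorgi iteration, uniform in $p$, with a barrier in doubled variables. The second says that the reciprocal of the upper limit of $|\nabla u|$ is a supersolution of the Jacobi equation on every leaf. It also detects thin layers of large gradient which are invisible in the limit of $u$. Together they give a covering of the critical set that can be iterated at fixed $p$.

\subsection{Structure of the paper}
Section \ref{sec:prel} recalls the known results we use and studies calibrated sets. Section \ref{sec:reg} deals with regular points of the leaves, and Section \ref{sec:sing} with singular ones. Section \ref{sec:geo} contains the proofs of the three theorems.

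\section{Preliminaries and notation}\label{sec:prel}

Until Section \ref{sec:geo} we work in $\R^n$. We write $x=(x',x_n)$, $B_r=B_r(0)$ and $H_s=\{x_n>s\}$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Nonlinear potential theory}
For a $p$-harmonic function $u$, with $1<p\le2$, we set
\[
\eps=p-1,\qquad V=|\nabla u|^{p-2}\nabla u,\qquad \nu=\nabla u/|\nabla u|,\qquad A=I-(2-p)\,\nu\otimes\nu .
\]
The symbol $\top$ denotes projection onto $\nu^\perp$. We use two facts.
\begin{itemize}
\item[(P1)] For fixed $p$, interior $C^{1,\gamma}$ estimates hold, uniformly for metrics $C^2$-close to the Euclidean one \cite{DiB83,Tol84}. Outside $\Crit(u)$ the function $u$ is smooth, and in the Euclidean case $A:\nabla^2u=0$.
\item[(P2)] If $u>0$ in $B_r(x)$, then $\eps|\nabla\log u(x)|\le C(n)/r$ \cite[Theorem 1.1]{KN09}. Hence $|\nabla u(x)|\le C(\eps r)^{-1}\osc_{B_r(x)}u$ for $u$ of any sign.
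\end{itemize}

\subsection{Minimizing boundaries}
A locally perimeter-minimizing set $E$ is identified with its open representative, whose boundary is the support of $D\one_E$. We denote by $\nu_E$ the inner normal and by $L=\Delta+|h|^2$ the Jacobi operator on $\reg\partial E$. The spine of a cone is the space of translations that preserve it.
\begin{itemize}
\item[(M1)] Minimizers are compact in $L^1_{\rm loc}$. Along a convergent sequence the perimeter measures converge, the boundaries converge locally in Hausdorff distance, and the convergence is smooth near regular points of the limit. The density ratio is monotone, it is constant only for cones, and it is at least $1+c(n)$ at singular points. The singular set has dimension at most $n-8$. The spine of a nonflat minimizing cone has dimension at most $n-8$, and in case of equality the cone is smooth away from its spine. A minimizer in $\R^n$ contained in a half-space is empty or a half-space. See \cite{Giu84,Sim83}.
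\item[(M2)] Two nested minimizers with a common boundary point coincide near that point \cite{Sim87}.
\item[(M3)] Let $E$ be minimizing in $B_R(x)$, $x\in\partial E$, and let $f\ge0$ be bounded and superharmonic on $\reg\partial E$. For $r\le c(n)R$, the average of $f$ on $\reg\partial E\cap B_r(x)$ is at most $C(n)$ times its infimum there \cite[Theorem 6]{BG72}. In particular, minimizing boundaries in $\R^n$ are connected.
\item[(M4)] One has $\int|h|^2\zeta^2\le\int|\nabla\zeta|^2$ on $\partial E$ for Lipschitz $\zeta$ with compact support. On the regular part of a minimizing cone, $|h|\,L|h|\ge2|h|^2/|x|^2$ weakly \cite{Sms68}, \cite[Appendix B]{Sim83}.
\end{itemize}

\subsection{Calibrated sets}
Let $V$ be a measurable field on an open set $U$, with $|V|\le1$ and $\Div V=0$. Mollifying $\one_E$ shows that $|\Div(\one_EV)|\le\|V\|_{L^\infty}|D\one_E|$ for every $E$ of locally finite perimeter. We say that $E$ is \emph{calibrated} if $\Div(\one_EV)=|D\one_E|$.

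\begin{lemma}\label{lem:cal}
Let $E,F$ be calibrated by $V$.
\begin{enumerate}
\item $E$ is locally minimizing.
\item If $E_l$ is calibrated by $V_l$, $E_l\to E'$ in $L^1_{\rm loc}$ and $V_l\rightharpoonup V'$ weakly$^*$, then $V'$ calibrates $E'$.
\item $E\cap F$ and $E\cup F$ are calibrated.
\item If $x\in\partial E\cap\partial F$, then $E=F$ near $x$. If moreover $U=\R^n$, then $E=F$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\zeta\ge0$ is a cut-off equal to $1$ near $E\triangle E'\Subset U$, then $\int\zeta|D\one_E|=-\int_{E'}V\cdot\nabla\zeta\le\int\zeta|D\one_{E'}|$. This is (1), and (2) is lower semicontinuity of the perimeter. Next,
\[
\Div(\one_{E\cap F}V)+\Div(\one_{E\cup F}V)=|D\one_E|+|D\one_F|\ge|D\one_{E\cap F}|+|D\one_{E\cup F}|,
\]
which forces (3) and equality. Thus a point $x\in\partial E\cap\partial F$ lies on the boundary of $E\cap F$ or of $E\cup F$. By (M2), that set coincides near $x$ with both $E$ and $F$. The last claim follows from the connectedness in (M3).
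\end{proof}

We call \emph{leaves} the boundaries of calibrated sets. Let $\Lambda$ be their union and $S$ the union of their singular sets. By (4), a normal $\nu_\Lambda$ is well defined on $\Lambda\smallsetminus S$.

\begin{lemma}\label{lem:near}
$\Lambda$ and $S$ are closed in $U$. Let $x_0$ be a regular point of a leaf $\Sigma=\partial E$, and let $d$ be the signed distance from $\Sigma$, positive in $E$. Then $|\nu_\Lambda-\nabla d|\le C|d|$ on $\Lambda$ near $x_0$.
\end{lemma}
\begin{proof}
Let $x_l\in\partial E_l$ tend to $x_0$, with $E_l$ calibrated. A subsequence of $E_l$ converges to a calibrated set whose boundary contains $x_0$, so $\Lambda$ is closed. If $x_0\in\reg\Sigma$, this limit equals $E$ near $x_0$. There $\partial E_l$ is a minimal graph converging smoothly to $\Sigma$, so $S$ is closed. The graph is either disjoint from $\Sigma$ or contained in it. Harnack's inequality and the gradient estimate for the difference of the two graphs give $|\nu_\Lambda-\nabla d|(x_l)\le C|d(x_l)|$, with $C$ independent of $l$. Since the sequence was arbitrary, the claim follows.
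\end{proof}

The second part of the next lemma is a variant of \cite[Proposition 3.3]{CMS23}.

\begin{lemma}\label{lem:cones}
Let $U=\R^n$.
\begin{enumerate}
\item If $H_0$ is calibrated, every calibrated set other than $\varnothing$ and $\R^n$ is some $H_s$.
\item If a nonflat cone $\bC$ with vertex $0$ and a cone $\bC'$ with vertex $y\in\partial\bC'$ are calibrated, then $y$ belongs to the spine of $\bC$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For a calibrated $E$, (M1) gives $E\cap H_0=H_s$ and $E\cup H_0=H_{s'}$, with $-\infty\le s'\le0\le s\le+\infty$. If $s'<0<s$, then $0\in\partial E$ but $E\ne H_0$, against Lemma \ref{lem:cal}(4). Hence $E=H_s$ or $E=H_{s'}$.

(2) A weak$^*$ limit of $V(R\,\cdot)$ as $R\to+\infty$ calibrates $\bC$ and $\bC'-y$, so $\bC'=\bC+y$. For $t>0$ the field $V(\cdot/t)$ calibrates $\bC$ and $\bC+ty$. If their boundaries meet for some $t$, the two sets coincide and we are done. Otherwise the connected set $\partial\bC+(0,+\infty)y$ lies on one side of $\partial\bC$, so $y\cdot\nu_\bC$ does not change sign. Then $J=|y\cdot\nu_\bC|$ is $0$-homogeneous and solves $LJ=0$. Applying (M3) to $J-\inf J$ shows that $J$ is constant. As $h\not\equiv0$, we get $J=0$, so $y$ is in the spine.
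\end{proof}

\section{Nonlinear potentials near regular leaves}\label{sec:reg}

We say that a sequence $(u_j)$ is \emph{admissible in $U$ with limit $V$} if $p_j=1+\eps_j\to1^+$ and, on every open $U'\Subset U$,
\[
u_j\text{ is $p_j$-harmonic for large }j,\qquad\limsup_j\sup_{U'}|V_j|\le1,\qquad V_j\rightharpoonup V\text{ weakly}^* .
\]
Here $V_j=|\nabla u_j|^{p_j-2}\nabla u_j$. The sets $\Lambda$ and $S$ refer to $V$. We use the upper semicontinuous limits
\[
{\limsup}^*f_j(x)=\lim_{r\to0}\limsup_j\sup_{B_r(x)}f_j,\qquad m={\limsup}^*|V_j|\le1 .
\]
This section is devoted to the following statement.

\begin{theorem}\label{thm:reg}
Let $(u_j)$ be admissible and $x_0\in\Lambda\smallsetminus S$. For every $\omega>0$ there is $r>0$ such that $|V_j-\nu_\Lambda(x_0)|\le\omega$ in $B_r(x_0)$ for all large $j$. In particular, a fixed neighborhood of $x_0$ contains no critical point of $u_j$ for large $j$.
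\end{theorem}

\begin{remark}\label{rmk:diag}
Suppose that the sets $(U-z_l)/r_l$ exhaust $\R^n$ and that $V(z_l+r_l\,\cdot)\rightharpoonup V'$. Then $r_l^{-1}u_{j_l}(z_l+r_l\,\cdot)$ is admissible in $\R^n$ with limit $V'$, whenever $j_l$ grows fast enough.
\end{remark}

\subsection{Construction of the leaves}

\begin{lemma}\label{lem:leaves}
Let $(u_j)$ be admissible in $U$. Assume that $x_j\to x\in U$, $y_j\to y\in U$, and that $a_j=u_j(y_j)-u_j(x_j)>0$ satisfies $a_j^{\eps_j}\to1$. Then a subsequence of $v_j=\min\{1,(u_j-u_j(x_j))_+/a_j\}$ converges in $L^1_{\rm loc}$ to some $v$, and locally uniformly on any open set where $v$ is constant. For almost every $s\in(0,1)$ the set $E_s=\{v>s\}$ is calibrated, $x\notin E_s$ and $y\in\overline{E_s}$.
\end{lemma}
\begin{proof}
Dividing $u_j$ by $a_j$ does not affect admissibility or $V$. So we may assume $u_j(x_j)=0$ and $u_j(y_j)=1$. For $0\le k<k'\le1$, let $f=\min\{(u_j-k)_+,k'-k\}$. Testing $\Div V_j=0$ with $\zeta f$, where $\zeta\ge0$, and using $t\le t^{p_j}+\eps_j$, we obtain
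\begin{equation}\label{eq:bv}
\int\zeta|\nabla f|\le-\int fV_j\cdot\nabla\zeta+\eps_j\int_{\{u_j>k\}}\zeta .
\end{equation}
For $k=0$, $k'=1$ this gives compactness in $L^1_{\rm loc}$, and $\int\zeta|Dv|\le-\int vV\cdot\nabla\zeta$ in the limit. By the coarea formula, almost every $E_s$ is calibrated.

On concentric balls $B_{r'}(z)\subset B_r(z)\Subset U$ with $r\le1$, \eqref{eq:bv} and the Sobolev inequality give
\[
(k'-k)\,|\{u_j>k'\}\cap B_{r'}(z)|^{1-1/n}\le\frac C{r-r'}\,|\{u_j>k\}\cap B_r(z)| .
\]
By De Giorgi's iteration, if $0\le s<s'\le1$ and $|\{u_j>s\}\cap B_r(z)|$ is small in terms of $n$, $r$ and $s'-s$, then $u_j\le s'$ in $B_{r/2}(z)$. Consequently, $v\le s$ near $z$ implies ${\limsup}^*v_j(z)\le s$. The same holds for $1-v_j$, and the remaining claims follow.
\end{proof}

\begin{corollary}\label{cor:m}
One has $\Lambda=\{m=1\}$. If $x\in\Lambda$, every subsequence of $(u_j)$ has a further subsequence to which Lemma \ref{lem:leaves} applies with $y=x$.
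\end{corollary}
\begin{proof}
If $x\in\Lambda$, then $\|V\|_{L^\infty(B_r(x))}=1$ for all $r$. Hence $m(x)=1$, also along any subsequence. Conversely, if $m(x)=1$, then $|V_j(z_j)|\to1$ along a subsequence, for some $z_j\to x$. By (P2), the oscillation of $u_j$ on $B_{\eps_j}(z_j)$ is at least $c\,\eps_j^2|\nabla u_j(z_j)|$. Its $\eps_j$-th power therefore tends to $1$. Lemma \ref{lem:leaves} applies with $y=x$ and gives $x\in\partial E_s$.
\end{proof}

\subsection{A uniform nondegeneracy estimate}
The proof below tests the equation with half-spaces in the gradient variable and averages over their directions. A similar device underlies the kinetic formulation of \cite{JP01}.

\begin{lemma}\label{lem:eps}
For every $\rho_0\in[1/2,1)$ there is $\delta=\delta(n,\rho_0)>0$ with the following property. If $1<p\le1+\delta$, $u$ is $p$-harmonic in $B_1$, $|V|\le2$ and $\int_{B_1}|V-e_n|^2\le\delta$, then $|V|\ge\rho_0$ and $\nu\cdot e_n\ge\rho_0$ in $B_{1/2}$.
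\end{lemma}
\begin{proof}
For $\rho\in[1/2,1)$ and $r\le1$, set
\[
\mathcal K_\rho=\{\xi:\xi_n-\rho|\xi|\ge\rho^{1/\eps}\},\qquad Y(\rho,r)=|\{x\in B_r:\nabla u(x)\notin\mathcal K_\rho\}| .
\]
We claim that, for $\rho+2\gamma<1$ and $1/2\le r<R\le1$,
\begin{equation}\label{eq:DG}
Y(\rho,r)\le C\big(\gamma(R-r)\big)^{-N}\,Y(\rho+2\gamma,R)^{\frac n{n-1}},
\end{equation}
where $C$ and $N$ depend only on $n$.

Let $\mathcal E=B_{\rho+2\gamma}(e_n)$ and $\phi(s)=\chi(s_+^\eps)$. Here $\chi$ is smooth and nonincreasing, equals $1$ on $[0,\rho]$, vanishes on $[\rho+2\gamma,+\infty)$, and $|\chi'|\le1/\gamma$. If $\xi\in\mathcal K_{\rho+2\gamma}$, then $\phi(\xi\cdot e)=\phi'(\xi\cdot e)=0$ for all $e\in\mathcal E$. If $\xi\notin\mathcal K_\rho$, then $\phi(\xi\cdot e)=1$ on a ball of radius $\gamma$ in $\mathcal E$, namely the one centered at $e_n-(\rho+\gamma)\xi/|\xi|$ when $\xi\neq0$.

\emph{Step 1.} Fix $e\in\mathcal E$ and write $u_e=e\cdot\nabla u$. The function $\phi=\phi(u_e)$ is smooth, because it equals $1$ near $\Crit(u)$. Put
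\[
Q_e=|\nabla u|^{p-2}A\nabla u_e\cdot\nabla u_e=\partial_eV\cdot\nabla u_e,\qquad
P_e=|\nabla u|^{2-p}\big(|e^\top|^2+(e\cdot\nu)^2/\eps\big).
\]
By Cauchy--Schwarz, $u_{ee}^2\le P_eQ_e$. Let $\zeta$ be a standard cut-off between $B_r$ and $B_R$. Testing $\Div V=0$ with $\partial_e(\zeta^2\phi)$ and integrating by parts the term $V\cdot\partial_e(\zeta^2\nabla\phi)$ gives
\[
\int\zeta^2|\phi'|Q_e=-\int\phi'u_{ee}\,V\cdot\nabla\zeta^2-\int\phi\,V\cdot\nabla\partial_e\zeta^2 .
\]
By Young's inequality, the left-hand side is at most $C(R-r)^{-2}\int_{B_R}(|\phi'|P_e+\phi)$. Since $2|u_{ee}|\le P_e+Q_e$, the function $f_e=\zeta^2\phi(u_e)$ satisfies
\begin{equation}\label{eq:fe}
\int|\partial_ef_e|\le C(R-r)^{-2}\int_{B_R}|\phi'|P_e+\phi .
\end{equation}
We integrate in $e$ at a fixed point, where $\nabla u=\xi$. If $\phi'(\xi\cdot e)\ne0$, then $|\xi|^{1-p}\le4$. Moreover $\int_{\mathcal E}|\phi'(\xi\cdot e)|\,de\le C/|\xi|$, because $\phi$ has total variation $1$. Finally, $|\phi'(s)|\le\eps s^{\eps-1}/\gamma$ gives
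\[
|\phi'(\xi\cdot e)|\,|\xi|^{2-p}(e\cdot\nu)^2/\eps\le|e\cdot\nu|^p/\gamma\le4/\gamma .
\]
Hence $\int_{\mathcal E}|\phi'|P_e\,de\le C/\gamma$, and \eqref{eq:fe} yields
\begin{equation}\label{eq:fe2}
\int_{\mathcal E}\|\partial_ef_e\|_{L^1}\,de\le C\gamma^{-1}(R-r)^{-2}\,Y(\rho+2\gamma,R).
\end{equation}

\emph{Step 2.} For $e^1,\dots,e^n\in\mathcal E$, Gagliardo's inequality in the coordinates given by these vectors reads
\[
|\det(e^1,\dots,e^n)|^{\frac1{n-1}}\int\prod_if_{e^i}^{\frac1{n-1}}\le\prod_i\|\partial_{e^i}f_{e^i}\|_{L^1}^{\frac1{n-1}} .
\]
We integrate it over $\mathcal E^n$. A fixed fraction of any ball of radius $\gamma$ lies at distance at least $\gamma/2$ from a given hyperplane. So the determinant is at least $(\gamma/2)^n$ on a fixed fraction of the $n$-tuples in that ball. The left-hand side is thus at least $c\gamma^{n^2+n/(n-1)}Y(\rho,r)$. Jensen's inequality and \eqref{eq:fe2} bound the right-hand side, and \eqref{eq:DG} follows.

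\emph{Step 3.} Let $\rho_1=(1+\rho_0)/2$. Iterating \eqref{eq:DG}, we get $Y(\rho_0,1/2)=0$ provided $Y(\rho_1,1)$ is small in terms of $n$ and $\rho_0$. Where $|V-e_n|\le\omega:=(1-\rho_1)/4$, we have $|V|(\nu\cdot e_n-\rho_1)^\eps\ge(1-\omega)(2\omega)^\eps\ge\rho_1$ for small $\eps$, that is, $\nabla u\in\mathcal K_{\rho_1}$. Hence $Y(\rho_1,1)\le\delta/\omega^2$. For small $\delta$, continuity gives $\nabla u\in\mathcal K_{\rho_0}$ throughout $B_{1/2}$, as required.
\end{proof}

\subsection{Flat limits}
To apply Lemma \ref{lem:eps} we need $V$ to be close to $\nu_\Lambda(x_0)$ on a ball centered at $x_0$. The calibration condition alone only gives the normal trace of $V$ on the leaf, so we use the equation once more.

\begin{lemma}\label{lem:flat}
Let $(u_j)$ be admissible in $\R^n$, let $H_0$ be calibrated, and set $T=\{s:H_s\text{ is calibrated}\}$. Then
\begin{enumerate}
\item $T$ is a closed interval;
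\item there is a sequence $s_l\to0^+$ with $m(s_le_n)\to1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $T$ is closed by Lemma \ref{lem:cal}(2), and $m(x)=1$ if and only if $x_n\in T$. We begin with two observations.
\begin{itemize}
\item[(A)] If $x_j\to x$, $y_j\to y$ and $\limsup(u_j(y_j)-u_j(x_j))_+^{\eps_j}\ge1$, then $x_n\le s\le y_n$ for some $s\in T$.
\item[(B)] If $s\in T$, $K_\pm\subset\{\pm(x_n-s)>0\}$ are compact and $t>0$, then $\inf_{K_+}u_j-\sup_{K_-}u_j\ge e^{-t/\eps_j}$ for large $j$.
\end{itemize}
In (A) the upper limit equals $1$ by admissibility, so Lemmas \ref{lem:leaves} and \ref{lem:cones}(1) apply. For (B), use Corollary \ref{cor:m} at $se_n$ along any subsequence. Almost every superlevel set of $v$ has $se_n$ on its boundary, so $v=\one_{H_s}$. By local uniform convergence, the difference in (B) is eventually at least $a_j/2$.

\emph{Step 1.} To prove (1) we may assume $0,1\in T$ and show that $[0,1]\subset T$. Fix $\rho\in(0,1/4)$. We claim that there is $\tau>0$ such that, for every $R$ and all $j$ large in terms of $R$,
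\begin{equation}\label{eq:almost}
u_j(y)-u_j(x)\ge-e^{-\tau/\eps_j}\quad\text{if }|x'|\le R,\ |x_n|\le1,\ |y-x|\le3,\ y_n-x_n\ge\rho .
\end{equation}
Otherwise, for $\tau=1/l$ there are violating pairs for infinitely many $j$, and we may assume that their components $x'$ converge to some $z_l'$. Translate by $(z_l',0)$ and use Remark \ref{rmk:diag}, choosing $j_l$ among these indices. We get an admissible sequence whose limit still calibrates $H_0$, and pairs converging to some $(x,y)$ with $y_n\ge x_n+\rho$. But (A), with the two points exchanged, gives $y_n\le x_n$. This proves the claim.

\emph{Step 2.} Fix $t\in(0,\tau/2]$ and a large $R$, and write $\eps=\eps_j$. Set $z=y-x-(1+\rho)e_n$ and
\[
Q(x,y)=|z|^2+|x'|^2/R^2,\qquad\Phi=e^{-t(1+Q)/\eps},\qquad\mathcal D=\{Q\le1,\ -\rho/2\le x_n\le1-\rho/2\}.
\]
We show that, for large $j$,
\begin{equation}\label{eq:barrier}
u_j(y)-u_j(x)\ge\Phi-2e^{-2t/\eps}\quad\text{on }\mathcal D .
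\end{equation}
Where $Q=1$, this follows from \eqref{eq:almost}. Where $x_n=-\rho/2$, or $x_n=1-\rho/2$, or $|z|\le\rho/4$, the points $x,y$ lie on opposite sides of $\partial H_0$ or of $\partial H_1$, at distance at least $\rho/4$ from it. There \eqref{eq:barrier} follows from (B).

If \eqref{eq:barrier} fails, $u_j(y)-u_j(x)-\Phi$ has an interior minimum with $|z|>\rho/4$. At this point
\[
\nabla u_j(y)=-\tfrac t\eps\Phi\,\nabla_yQ,\qquad\nabla u_j(x)=\tfrac t\eps\Phi\,\nabla_xQ,\qquad\nabla_yQ=2z,\qquad|\nabla_xQ+2z|\le2/R .
\]
For $R>4/\rho$ both gradients are nonzero, and their directions satisfy $|\nu_x-\nu_y|\le8/(\rho R)$. Hence $u_j$ is smooth near $x$ and $y$, and for all $a,b\in\R^n$
\[
\nabla^2u_j(y)(b,b)-\nabla^2u_j(x)(a,a)\ge\frac t\eps\Phi\Big[\frac t\eps\big(\nabla Q\cdot(a,b)\big)^2-2|b-a|^2-\frac{2|a'|^2}{R^2}\Big].
\]
Choose orthonormal bases $(a_i)$ of $\nu_x^\perp$ and $(b_i)$ of $\nu_y^\perp$ with $|a_i-b_i|\le|\nu_x-\nu_y|$, and let $(a_n,b_n)=\sqrt\eps\,(-\nu_x,\nu_y)$. Summing over these $n$ pairs, the left-hand side vanishes by (P1). Since $|\nabla Q\cdot(a_n,b_n)|=\sqrt\eps\,(|\nabla_xQ|+|\nabla_yQ|)\ge\sqrt\eps\,\rho/2$, we obtain
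\[
0\ge t\rho^2/4-C(\rho R)^{-2}-C\eps .
\]
This is false if we choose first $R$ and then $j$ large, which proves \eqref{eq:barrier}.

Now take $x=se_n$ and $y=(s+2\rho)e_n$, with $0\le s\le1-2\rho$. Then $Q=(1-\rho)^2<1$, so $u_j(y)-u_j(x)\ge e^{-2t/\eps_j}$ for large $j$. As $t$ is arbitrarily small, (A) shows that $T$ meets $[s,s+2\rho]$. Letting $\rho\to0$ proves (1).

\emph{Step 3.} If $T$ contains a positive number, (2) follows from (1). Assume it does not. By (A), there is $\tau>0$ such that $u_j\le u_j(e_n)+e^{-\tau/\eps_j}$ in $B_3$ for large $j$. Set
\[
w_j=-\eps_j\log\big(u_j(e_n)+2e^{-\tau/\eps_j}-u_j\big).
\]
By (P2), a subsequence converges uniformly in $B_2$ to a continuous function $w$ with $w(e_n)=\tau$. By (B), $w\le0$ on $\{x_n<0\}$, hence $w(0)\le0$.

For $t\in(0,\tau)$ let $s_t\in(0,1)$ be the largest $s\le1$ with $w(se_n)=t$. For $s\in(s_t,1]$ we have $w(se_n)>t$, so $(u_j(se_n)-u_j(s_te_n))^{\eps_j}\to e^{-t}$. The mean value theorem gives $m(s_te_n)\ge e^{-t}$. As $t\to0^+$, $s_t$ decreases to some $s_*\ge0$, and $m(s_*e_n)=1$ by upper semicontinuity. Thus $s_*\in T$, so $s_*=0$ and (2) holds.
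\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}
Assume $x_0=0$ and $\nu_\Lambda(0)=e_n$. Let $\mathcal T$ be the set of weak$^*$ limits of $V(r\,\cdot)$ along sequences $r\to0$. It is weakly$^*$ closed and invariant under dilations. Each of its elements calibrates $H_0$ and, by Remark \ref{rmk:diag}, is the limit of an admissible sequence in $\R^n$.

Take one element, and dilate it by the factors $s_l$ of Lemma \ref{lem:flat}(2). In Remark \ref{rmk:diag} we can choose $j_l$ so that the new sequence has $m(e_n)=1$. By Lemma \ref{lem:flat}(1), its limit is an element of $\mathcal T$ with $[0,1]\subset T$. A further blow-up gives an element with $[0,+\infty)\subset T$, a property that all later blow-ups retain. Now apply Lemma \ref{lem:flat}(2) to the reflected functions $-u_j(-x)$ and dilate again. We obtain $V'\in\mathcal T$ calibrating $H_s$ for all $s\ge-1$. Integrating the calibration identity in $s$ gives $V'\cdot e_n=1$ almost everywhere in $B_1$.

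Thus, for every $\delta\in(0,1)$, there is $r>0$ such that the average of $1-V\cdot e_n$ on $B_{2r}$ is less than $\delta$. For large $j$ the same holds for $V_j$, and $|V_j|\le1+\delta$ on $B_{2r}$. The average of $|V_j-e_n|^2$ is then at most $5\delta$. Lemma \ref{lem:eps}, with $\rho_0$ close to $1$, concludes the proof. \qed

\section{Nonlinear potentials near singular leaves}\label{sec:sing}

In this section $(u_j)$ is admissible in $B_2$, with $|\nabla u_j|\le1$, and
\[
G={\limsup}^*|\nabla u_j| .
\]
If $G(x)>0$ then $m(x)=1$, so $G$ vanishes outside $\Lambda$. We fix $a\in\R$ and $\sigma$ such that
\begin{equation}\label{eq:range}
0<\sigma\le1,\qquad a+2\sigma>n-8 .
\end{equation}

\begin{theorem}\label{thm:cover}
For every $\omega>0$, the set $S\cap\overline B_1$ is covered by finitely many balls $B_{r_i}(x_i)$, with $x_i\in\overline B_1$ and $r_i\le\omega$, such that
\[
\sum_ir_i^a\Big(\sup_{\overline B_{2r_i}(x_i)}G\Big)^\sigma\le\omega .
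\]
\end{theorem}

\subsection{Main computations}
Let $u$ be $p$-harmonic. At a noncritical point, let $h$ be the restriction of $\nabla^2u/|\nabla u|$ to $\nu^\perp$ and let $b=\nabla^\top\log|\nabla u|$. The equation gives
\[
\mathcal N:=\frac{\nabla^2u}{|\nabla u|}=h+b\otimes\nu+\nu\otimes b-\frac{\tr h}\eps\,\nu\otimes\nu .
\]

\begin{lemma}\label{lem:comp}
Outside $\Crit(u)$,
\begin{equation}\label{eq:boch}
A:\nabla^2|\nabla u|=|\nabla u|\big(|h|^2+(3-p)|b|^2\big).
\end{equation}
Let $\nu_0$ be a unit vector and $h_0$ a symmetric matrix with $h_0\nu_0=0$. Set $X=-h_0(x-x_0)$ and $f=|\nabla u|+X\cdot\nabla u$. If $\eps+|x-x_0|+|\nu-\nu_0|\le\delta$ and $\delta$ is small, then
\begin{equation}\label{eq:corr}
A:\nabla^2f\ge-(|h_0|^2+C\delta)|\nabla u|+(2-C\delta)\frac{|\nabla^\top f|^2}{|\nabla u|},
\end{equation}
where $C$ and the smallness of $\delta$ depend only on $n$ and $|h_0|$.
\end{lemma}
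\begin{proof}
Differentiating $A:\nabla^2u=0$ gives $A:\nabla^2u_e=2(2-p)|\nabla u|\,b\cdot\mathcal Ne$. Therefore
\[
\frac{A:\nabla^2|\nabla u|}{|\nabla u|}=2(2-p)|b|^2+\tr\big(A\mathcal N(I-\nu\otimes\nu)\mathcal N\big)=2(2-p)|b|^2+|h|^2+\eps|b|^2,
\]
which is \eqref{eq:boch}. Similarly,
\[
\frac{A:\nabla^2(X\cdot\nabla u)}{|\nabla u|}=2(2-p)\big(h(b,X)+|b|^2\,\nu\cdot X\big)-2\big(h_0:h+p\,h_0(\nu,b)-h_0(\nu,\nu)\tr h\big),
\]
and $\nabla^\top f/|\nabla u|=b+hX+(\nu\cdot X)b-(h_0\nu)^\top$. Since $|X|+|h_0\nu|\le C\delta$, we obtain
\[
\frac{A:\nabla^2f}{|\nabla u|}\ge(1-C\delta)|h|^2-2h_0:h+(2-C\delta)\frac{|\nabla^\top f|^2}{|\nabla u|^2}-C\delta .
\]
Minimizing in $h$ gives \eqref{eq:corr}.
\end{proof}

\subsection{The Jacobi inequality}
Consider the following property of a bounded upper semicontinuous function $G\ge0$ on the regular part of a minimizing boundary.
\begin{itemize}
\item[(J)] If $\psi$ is $C^2$ and $\psi G$ has a positive local maximum at $x_0$, then $L\psi(x_0)\le0$.
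\end{itemize}
It says that $1/G$ is a viscosity supersolution of the Jacobi equation. In particular, $\min\{1/G,c\}$ is superharmonic for every $c>0$. By the usual stability argument \cite{CIL92}, (J) passes to ${\limsup}^*$ along smoothly converging hypersurfaces.

\begin{proposition}\label{prop:J}
The function $G={\limsup}^*|\nabla u_j|$ satisfies {\rm(J)} on the regular part of every leaf $\Sigma$.
\end{proposition}
\begin{proof}
We use a perturbed test function, in the spirit of \cite{Eva89}. Given $\psi$ and $x_0$ as in (J), set $\varphi=(\psi G)(x_0)/\psi+|x-x_0|^4$. Then $\varphi\ge G$ on $\Sigma$ near $x_0$, with equality only at $x_0$. It suffices to prove
\begin{equation}\label{eq:goal}
\Delta_\Sigma\varphi\ge|h|^2\varphi+2|\nabla\varphi|^2/\varphi\quad\text{at }x_0 .
\end{equation}
Let $d$ be as in Lemma \ref{lem:near}, and extend $\varphi$ to be constant along the normals to $\Sigma$. Define $X$ and $f_j$ as in Lemma \ref{lem:comp}, with $\nu_0=\nabla d(x_0)$ and $h_0=\nabla^2d(x_0)$. By Theorem \ref{thm:reg}, on a small closed ball around $x_0$ the function $f^*={\limsup}^*f_j$ equals $G(1+X\cdot\nu_\Lambda)$ on $\Lambda$ and vanishes elsewhere. Set
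\[
\Phi_0=\varphi\,(1+X\cdot\nabla d),\qquad\Phi_\ell=\Phi_0+\ell d^2 .
\]
On $\Sigma$, the function $f^*-\Phi_0$ has a strict maximum $0$ at $x_0$. Hence, as $\ell\to+\infty$, any maximum points $x_\ell$ of $f^*-\Phi_\ell$ in the ball satisfy
\[
x_\ell\to x_0,\qquad\ell\, d(x_\ell)^2\to0,\qquad G(x_\ell)\to\varphi(x_0)>0 .
\]
For fixed large $\ell$, along a subsequence in $j$, maximum points of $f_j-\Phi_\ell$ converge to one such $x_\ell$. At these points $|\nabla u_j|\to G(x_\ell)$ and, by Theorem \ref{thm:reg}, $\nabla u_j/|\nabla u_j|\to\nu:=\nu_\Lambda(x_\ell)$. Passing to the limit in \eqref{eq:corr}, we get at $x_\ell$
\[
\tr_{\nu^\perp}\nabla^2\Phi_\ell\ge-(|h_0|^2+o(1))\,G+(2-o(1))\,|\nabla^\top\Phi_\ell|^2/G,
\]
where $o(1)\to0$ as $\ell\to+\infty$.

We have $|\nu-\nabla d|\le C|d|$ by Lemma \ref{lem:near}, and $|\Delta d|\le C|d|$ by minimality. So $\nabla^\top(\ell d^2)$ and $\tr_{\nu^\perp}\nabla^2(\ell d^2)$ are $O(\ell d^2)$ at $x_\ell$. In the limit, using minimality again,
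\[
\Delta_\Sigma\Phi_0\ge-|h_0|^2\varphi+2|\nabla\varphi|^2/\varphi\quad\text{at }x_0 .
\]
Finally, $X\cdot\nabla d=-|h_0(x-x_0)|^2+O(|x-x_0|^3)$, so $\Delta_\Sigma\Phi_0=\Delta_\Sigma\varphi-2|h_0|^2\varphi$ at $x_0$. This is \eqref{eq:goal}.
\end{proof}

\subsection{Decay near a cone}
For a nonflat minimizing cone $\bC$ with $k$-dimensional spine, set $\kappa=2$ if $k=n-8$ and $\kappa=1$ otherwise. The next lemma adapts the decay estimates of \cite{Sim08,Wan24} to (J). The eigenvalue bound in its first step goes back to \cite{Sms68,Zhu18}.

\begin{lemma}\label{lem:decay}
For $0<\lambda<\kappa$ there are $\theta_0\in(0,1/4)$ and $\delta_0>0$ with the following property. If $E$ is minimizing in $B_1$, $|(E\triangle\bC)\cap B_1|\le\delta_0$, and $G$ satisfies {\rm(J)} on $\reg\partial E$, then
\[
\sup_{B_{\theta_0}\cap\reg\partial E}G\le\theta_0^\lambda\sup_{B_1\cap\reg\partial E}G .
\]
\end{lemma}
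\begin{proof}
\emph{Step 1.} Let $Z=\reg\partial\bC\cap\partial B_1$ and let $\rho$ be the distance from the spine. The function $f=|h|\rho^{1-\kappa}$ is homogeneous of degree $-\kappa$ and satisfies $fLf\ge0$ weakly. For $\kappa=1$ this is (M4). For $\kappa=2$, apply (M4) on the $7$-dimensional factor of $\partial\bC$, together with $\Delta\rho^{-1}=-4\rho^{-3}$ and $2\nabla|h|\cdot\nabla\rho^{-1}=2|h|\rho^{-3}$. Hence, for Lipschitz $\zeta$ with compact support in $Z$,
\[
\int_Z|\nabla(\zeta f)|^2-|h|^2(\zeta f)^2\le-\kappa(n-3-\kappa)\int_Z(\zeta f)^2+\int_Zf^2|\nabla\zeta|^2 .
\]
There are cut-offs $\zeta\to1$ for which the last term tends to $0$. If $\kappa=2$, then $f\le C\rho^{-2}$, and cutting off at $\rho\sim s$ costs $O(s^{-6}s^7)$. If $\kappa=1$, stability and homogeneity give $\int_{Z\cap B_s(z)}|h|^2\le Cs^{n-4}$. Cutting off on balls of radii $s_i$ that cover the singular set of the link then costs $C\sum s_i^{n-6}$, which can be made arbitrarily small.

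Fix $\lambda'\in(\lambda,\kappa)$ and note that $\kappa<(n-3)/2$. We obtain a smooth connected domain $D\Subset Z$ on which the first Dirichlet eigenvalue $\mu$ of $-\Delta_Z-|h|^2$ satisfies
\[
-(n-3)^2/4\le\mu<-\lambda'(n-3-\lambda').
\]
The lower bound follows from stability and the sharpness of Hardy's inequality. Let $\phi>0$ be the eigenfunction with $\max\phi=1$. For $s>0$ and $r=|x|$, the function $\psi_s=(r^{-\lambda'}-s\,r^{-(n-3)/2})\phi$ satisfies $L\psi_s>0$ on the cone over $D$.

\emph{Step 2.} Let $E_l\to\bC$ in $L^1(B_1)$ be minimizers, and let $G_l\le1$ satisfy (J) on $\reg\partial E_l$. Then $G_\infty={\limsup}^*G_l$ satisfies (J) on $\reg\partial\bC\cap B_1$. On the compact closure of $\{\psi_s>0,\ r\le1/2\}$, a positive maximum of $\psi_sG_\infty$ can only be attained at $r=1/2$. Letting $s\to0$, we find $G_\infty\le8r^{\lambda'}$ where $\phi>1/2$ and $r\le1/2$.

Thus, for fixed small $\theta_0$ and large $l$, we have $G_l\le9\theta_0^{\lambda'}$ on a subset of $\partial E_l\cap B_{\theta_0}$ of area at least $c\,\theta_0^{n-1}$. Apply (M3) to $\min\{1/G_l,\theta_0^{-\lambda'}\}$ on a ball of radius $2\theta_0$ centered at a point of $\partial E_l$ close to $0$. It gives $G_l\le C\theta_0^{\lambda'}$ in $B_{\theta_0}$, with $C$ independent of $\theta_0$ and of the sequence. Choose $\theta_0$ with $C\theta_0^{\lambda'}\le\theta_0^\lambda$. The existence of $\delta_0$ follows by contradiction.
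\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}
We may assume $n\ge8$, since otherwise $S=\varnothing$. Let $K\subset S$ be compact. For each $y\in K$ choose a calibrated set $E_y$ with $y\in\partial E_y$, and let $\Theta_y(r)$ be its density ratio in $B_r(y)$. Put
\[
\Gamma(y,r)=\sup\{G(z):z\in B_{3r}(y)\smallsetminus S\}.
\]

\emph{Step 1.} We claim that there is $\delta>0$ with the following property. Suppose that $r\le\delta^2$, $x\in F\subset K$, and $\Theta_y(r/\delta)-\Theta_y(0^+)\le\delta$ for all $y\in F$. Then, for some $\theta\le1/2$, the set $F\cap B_r(x)$ is covered by balls $B_{\theta r}(y_1),\dots,B_{\theta r}(y_N)$ centered in it, with
\begin{equation}\label{eq:step}
N\theta^{n-3}\le\frac12,\qquad\theta^a\sum_i\Gamma(y_i,\theta r)^\sigma\le\frac12\,\Gamma(x,r)^\sigma .
\end{equation}
Suppose that the claim fails for $\delta_l\to0$, with data $r_l,x_l,F_l$. Rescale so that $B_{r_l}(x_l)$ becomes $B_1$. Along a subsequence, the rescaled fields converge weakly$^*$ to some $V'$ on $\R^n$. By (M1), the sets $E_{x_l}$ converge to a nonflat cone $\bC$ calibrated by $V'$. If $y_l\in F_l\cap B_1$ tends to $y$, then $E_{y_l}$ subconverges to a calibrated cone with vertex $y$. By Lemma \ref{lem:cones}(2), $y$ lies in the spine of $\bC$, whose dimension we call $k$. Hence, for fixed $\theta$ and large $l$, a maximal $\theta$-separated subset of $F_l\cap B_1$ has $N\le C\theta^{-k}$ points.

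By \eqref{eq:range} we have $a+\sigma\kappa>k$, both for $k=n-8$ and for $k\le n-9$. Choose $\lambda\in(0,\kappa)$ with $a+\sigma\lambda>k$, and let $\theta_0,\delta_0$ be given by Lemma \ref{lem:decay}. By compactness and Lemma \ref{lem:cal}(2),(4), there is $\vartheta\in(0,\theta_0)$ such that
\begin{equation}\label{eq:close}
|(E\triangle\bC)\cap B_1|\le\delta_0/2
\end{equation}
whenever one field on $\R^n$ calibrates both $\bC$ and $E$, and $\partial E$ meets $\overline B_\vartheta$.

Fix $\theta<\vartheta/3$, and let $I\ge1$ be the largest integer with $\vartheta\theta_0^{I-1}\ge3\theta$. Then $3\theta\le\theta_0^I<3\theta/\vartheta$. Take any $y_l\in F_l\cap B_1$ and any leaves $\partial E_l$ meeting $B_{3\theta}(y_l)$. Along a subsequence, $y_l$ tends to a point $y$ of the spine, and $E_l$ tends to a set calibrated by $V'$ whose boundary meets $\overline B_{3\theta}(y)$. This limit satisfies \eqref{eq:close} at the scales $\theta_0^i$ around $y$, for $0\le i<I$. So, for large $l$, Proposition \ref{prop:J} and Lemma \ref{lem:decay} apply $I$ times to $\partial E_l$ around $y_l$. Since $G$ vanishes off the leaves, we conclude that, for large $l$,
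\[
\Gamma(y,\theta)\le(3\theta/\vartheta)^\lambda\,\Gamma(0,1)\qquad\text{for all }y\in F_l\cap B_1 .
\]
Now $k<n-3$ and $a+\sigma\lambda>k$, so \eqref{eq:step} holds if $\theta$ is small. This contradiction proves the claim.

\emph{Step 2.} The set $K$ is the union, over large integers $l$, of the sets $\{y\in K:\Theta_y(1/l)-\Theta_y(0^+)\le\delta\}$. Cover the $l$-th set by finitely many small balls centered in it, and iterate Step 1. After sufficiently many iterations, the radii and the two sums
\[
\sum r_i^{n-3},\qquad\sum r_i^a\,\Gamma(x_i,r_i)^\sigma
\]
are all less than $2^{-l}\omega$. By compactness, $K$ has a finite cover with radii and both sums at most $\omega$. In particular, $\Hff^{n-3}(S)=0$.

\emph{Step 3.} It remains to prove that $G\le\Gamma(x,r)$ on $\overline B_{2r}(x)$. It is enough to show
\begin{equation}\label{eq:polar}
G(z)\le G_s:=\sup_{\partial B_s(z)\smallsetminus S}G\qquad\text{whenever }B_s(z)\Subset B_2 .
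\end{equation}
This is a removability argument of the kind studied in \cite{HL14}. Given $\delta>0$, cover $S\cap\partial B_s(z)$ by finitely many balls $B_{s_i}(z_i)$ with $z_i\in\partial B_s(z)$ and $\sum s_i^{n-3}\le\delta$. Set $P(x)=\sum_i(s_i/|x-z_i|)^{n-3}$. For every matrix $A$ with eigenvalues $1,\dots,1,\eps$ we have
\[
A:\nabla^2|x|^{3-n}\le(n-3)|x|^{1-n}(n-1-\tr A)<0 .
\]
By \eqref{eq:boch}, $|\nabla u_j|-P$ cannot have a positive maximum inside $B_s(z)$. On the sphere it is at most $G_s+\delta$ for large $j$, because $P\ge1\ge|\nabla u_j|$ on the small balls. Hence $G(z)\le G_s+\delta+s^{3-n}\delta$, and \eqref{eq:polar} follows. Taking $K=S\cap\overline B_1$ in Step 2 completes the proof. \qed

\section{Geometric consequences}\label{sec:geo}

We now return to a fixed exponent $p$. In coordinate charts, balls and derivatives are the Euclidean ones.

\subsection{A Sard-type theorem}

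\begin{proposition}\label{prop:one}
Assume \eqref{eq:range}. There is $p_*=p_*(n,a,\sigma)>1$ such that for every $p\in(1,p_*)$ there is $\delta\in(0,1)$ with the following property. Let $u$ be $p$-harmonic in $B_2$ for a smooth metric with $\|g_{ij}-\delta_{ij}\|_{C^2}\le\delta$, and let $|\nabla u|\le1$. Then $\overline B_1\cap\{|\nabla u|\le\delta\}$ is covered by finitely many balls $B_{r_i}(x_i)$, with $x_i\in\overline B_1$, $r_i\le1/4$ and
\begin{equation}\label{eq:half}
\sum_ir_i^a\Big(\sup_{B_{2r_i}(x_i)}|\nabla u|\Big)^\sigma\le\frac12 .
\end{equation}
\end{proposition}
\begin{proof}
We first show that, for the Euclidean metric and $p$ close to $1$, the set $\overline B_1\cap\Crit(u)$ has such a cover with sum at most $1/4$. Otherwise there is an admissible sequence of counterexamples. We cover $\overline B_1$ by three kinds of balls. On $S$ we use Theorem \ref{thm:cover} with $\omega=1/8$. At points outside $\Lambda$ we use small balls whose closed doubles miss $\Lambda$, so that $G=0$ on them. At points of $\Lambda\smallsetminus S$ we use the balls of Theorem \ref{thm:reg}. Take a finite subcover. For large $j$ the balls of the third kind contain no critical point of $u_j$, and we discard them. The sum over the others has upper limit at most $1/8$, a contradiction.

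Now fix $p<p_*$ and suppose that the proposition fails for $\delta_l\to0$. By (P1), up to additive constants and a subsequence, the counterexamples converge in $C^1_{\rm loc}(B_2)$ to a Euclidean $p$-harmonic function $u$. The cover just constructed for $u$ contains $\overline B_1\cap\{|\nabla u_l|\le\delta_l\}$ and satisfies \eqref{eq:half} for large $l$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Fix $(a,\sigma)$ satisfying \eqref{eq:range} and $p<p_*(n,a,\sigma)$. The statements are local. After rescaling a normal chart, we may assume that the metric on $B_2$ satisfies the bound of Proposition \ref{prop:one} and that $\nabla u$ is bounded. The metric bound persists when any smaller ball is rescaled to $B_2$.

For $B=B_r(x)$ write $r_B=r$ and $M_B=\sup_{B_{2r}(x)}|\nabla u|$. If $M_B>0$, apply Proposition \ref{prop:one} to $u(x+r\,\cdot)/(rM_B)$. This gives finitely many children of $B$, which cover $B\cap\{|\nabla u|\le\delta M_B\}$. If $M_B=0$, the ball has no children. Starting from $B_1$, we obtain generations $\mathcal B_l$ of balls with radii at most $4^{-l}$ and
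\begin{equation}\label{eq:tree}
\sum_{B\in\mathcal B_l}r_B^aM_B^\sigma\le C2^{-l}.
\end{equation}
On the balls with $M_B=0$, the function $u$ takes only countably many values. Every critical point in $B_1$ with any other value lies in a ball of each generation. Note also that $u(B)$ is an interval of length at most $2r_BM_B$.

(1) Take $a=\sigma=\tau$, which is allowed since $\tau<1$ and $3\tau>n-8$. By \eqref{eq:tree}, $\sum_{\mathcal B_l}|u(B)|^\tau\to0$.

(2) Take $\sigma=1$ and $a=1+s$, with $s=n-11+\eta$. By \eqref{eq:tree}, the functions $N_l=\sum_{\mathcal B_l}r_B^s\one_{u(B)}$ satisfy $\int_\R N_l\le C2^{-l}$. Hence $N_l(t)\to0$ for almost every $t$, which is the claim.

(3) Take $\sigma=1$ and $a=n-q$, which is allowed since $q<10$. Every noncritical point $z\in B_1$ belongs to one of the sets $R_B=B\cap\{|\nabla u|>\delta M_B\}$. Otherwise $z$ would lie in a ball of each generation with $|\nabla u(z)|\le\delta M_B$, whereas $M_B\to|\nabla u(z)|>0$ along these balls. By (P1), around each point of $R_B$ there is a ball of radius $c\,r_B$ on which $|\nabla u|\ge\delta M_B/2$. Schauder estimates then give $|\nabla^2u|\le CM_B/r_B$ on $R_B$. Therefore
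\[
\int_{B_1\smallsetminus\Crit(u)}|\nabla u|^{1-q}|\nabla^2u|^q\le C\sum_l\sum_{B\in\mathcal B_l}r_B^{n-q}M_B<+\infty .
\]
The covariant Hessian differs from the coordinate one by $O(|\nabla u|)$, which does not affect the estimate.
\end{proof}

\subsection{Level sets and monotonicity formulas}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{local} to $u=e^{-w_p/(p-1)}$. The sets $\{t_1\le w_p\le t_2\}$ are compact in $M\smallsetminus\Omega$, so $\mathcal C$ is relatively closed. Away from critical points, $\partial\Omega_t$ coincides with the smooth hypersurface $\{w_p=t\}$. This gives (2) and the first two assertions of (1). Near a regular value both $\MF_p$ and the right-hand side of \eqref{eq:mono} are smooth, so the identity, which holds almost everywhere by \cite{BPP}, holds at every point.

By the coarea formula, $\Crit(w_p)$ is $\Hff^{n-1}$-negligible in almost every level set. Outside it,
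\[
|h|+\frac{|\nabla|\nabla w_p||}{|\nabla w_p|}\le2\frac{|\nabla^2w_p|}{|\nabla w_p|}\le2\frac{|\nabla^2u|}{|\nabla u|}+\frac{2|\nabla w_p|}{p-1}.
\]
So \eqref{eq:Lq} follows from Theorem \ref{local}(3) and the coarea formula. Finally, the field $e^{-w_p}|\nabla w_p|^{p-2}\nabla w_p$ is divergence free, so $\int_{\partial\Omega_t}|\nabla w_p|^{p-1}$ is a constant multiple of $e^t$ for almost every $t$. For $\alpha\ge2$, \eqref{eq:mono} and H\"older's inequality give
\[
|\MF_p'(t)|^{q/2}\le C\int_{\partial\Omega_t}|\nabla w_p|^{p-1}\SQ_p^{q/2}\,d\Hff^{n-1}
\]
for almost every $t\in(t_1,t_2)$. The right-hand side is integrable in $t$ by \eqref{eq:Lq}.
\end{proof}

\subsection{Optimality of the exponent}

\begin{proof}[Proof of Theorem \ref{sharp}]
It suffices to treat $n=8$, since we can multiply by a flat torus. For $z=(x,y)\in\R^4\times\R^4$, set $r=|z|$ and $\gamma=(|x|^2-|y|^2)/r^2$. We use the subsolution $f=r^3\gamma$ of Bombieri, De Giorgi and Giusti \cite{BDG69}. With $\nu=\nabla f/|\nabla f|$, a computation gives
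\[
\Delta f=11r\gamma,\qquad|\nabla f|^2=r^4(4+5\gamma^2),\qquad\nabla^2f(\nu,\nu)=r\gamma\Big(6+\frac{20(1-\gamma^2)}{4+5\gamma^2}\Big).
\]
The last bracket is at most $11$. Hence $f$ is $p$-subharmonic in $\{\gamma>0\}$ for every $p\in(1,2]$.

Endow $\mathbb S^8=\R^8\cup\{\infty\}$ with an $O(8)$-invariant metric that is Euclidean on $B_4$. Let $\Omega=\{(|x|-2)^2+|y|^2\le1/4\}$, and let $\Omega'$ be its image under the swap of $x$ and $y$. Let $u$ be $p$-harmonic outside $\Omega\cup\Omega'$, with $u=1$ on $\partial\Omega$ and $u=-1$ on $\partial\Omega'$. Then $w_p=-(p-1)\log\frac{1+u}2$ solves \eqref{eq:w} on $M=\mathbb S^8\smallsetminus\Omega'$ and has compact sublevel sets. As in \cite{BPP}, completeness of $M$ is not required.

By uniqueness, $u$ is invariant under $O(4)\times O(4)$ and odd under the swap. It is therefore positive where $\gamma>0$. The Hopf lemma gives $u\ge cf$ on $\partial B_1\cap\{\gamma\ge0\}$, and by comparison the same holds on $B_1\cap\{\gamma\ge0\}$. Since $u$ has mean zero on $B_s$, the Poincar\'e inequality yields
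\[
\int_{B_s}|\nabla u|\ge\frac cs\int_{B_s}|u|\ge c\,s^{10}\qquad\text{for all }s\le1 .
\]
Thus $\int_{B_s}|\nabla u|\,r^{-10}$ does not tend to $0$ with $s$, and so it is infinite.

At a noncritical point of $B_1$ with $x,y\ne0$, the invariant level set has among its principal curvatures $\nu_1/|x|$ and $\nu_2/|y|$, where $\nu_1^2+\nu_2^2=1$. Hence $|h|\ge1/r$, and $\int_{B_1}|\nabla w_p||h|^{10}=+\infty$. Since $\overline B_1$ is contained in some $\{t_1\le w_p\le t_2\}$ with $t_1>0$, the coarea formula concludes the proof.
\end{proof}

\end{document}
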